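\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\Eh}{\widehat{\mathrm{E}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Disc}{\operatorname{Disc}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\numberwithin{equation}{section}

\begin{document}
\title{Correlation of long divisor sums and the Elliott--Halberstam problem over $\FF_q[T]$}
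\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\eta>0$ and let $q$ be large in terms of $\eta$. We evaluate, with a power saving, the correlation of $\sum_{b\mid f}\alpha(b)$ and $\sum_{d\mid f+\Delta}\beta(d)$ over monic $f\in\FF_q[T]$ of degree $n$. The coefficients are arbitrary and may be supported in degrees up to $(1-\eta)n$, and the shift has degree at most a small multiple of $n$. Earlier methods give a power saving only for degrees slightly above $n/2$. We deduce that, for $\theta<1$ and $q$ large in terms of $\theta$ alone, every factorization function has level of distribution $\theta$ in a fixed residue class. The same holds for the convolution of a long factorization function with an arbitrary function. The proof establishes homological stability for the varieties of closed walks in a divisibility graph.
\end{abstract}
\maketitle

\section{Introduction}
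We work in the polynomial ring $\FF_q[T]$, where the finite field $\FF_q$ may have any characteristic. Divisors are always monic.
\begin{itemize}
\item The monic polynomials of degree $n$ form the set $\M_n$, with indicator function $1_n$. We write $|f|=q^{\deg f}$, and $\phi$ is Euler's function.
\item Dirichlet convolution is written $*$, so that $(1*\alpha)(f)=\sum_{b\mid f}\alpha(b)$.
\item The mean over a finite set $S$ is $\EE_S$. For $\alpha\colon\M_m\to\mathbb C$ we put $\|\alpha\|^2=\EE_{\M_m}|\alpha|^2$.
\item If $F$ is periodic modulo some polynomial, $\Eh F$ is its mean over a full period.
\end{itemize}

The von Mangoldt function $\Lambda$, the divisor functions $d_k$ and sieve weights are all usually studied by writing them as divisor sums. Their shifted correlations then become means of the form
\begin{equation}\label{eq:corr}
\EE_{f\in\M_n}(1*\alpha)(f)\,(1*\beta)(f+\Delta),\qquad \alpha\colon\M_m\to\mathbb C,\quad\beta\colon\M_{m'}\to\mathbb C.
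\end{equation}
For $m+m'\le n$ the Chinese Remainder Theorem evaluates \eqref{eq:corr}. Beyond that point, most pairs $(b,d)$ admit no $f$ with $b\mid f$ and $d\mid f+\Delta$. One must show that the remaining pairs are spread so evenly that no choice of $\alpha$ and $\beta$ can single them out.

Over the integers this is the determinant equation of Duke, Friedlander and Iwaniec \cite{DFI}. For integers of size $X$ and divisors of size $X^\theta$, they obtained a power saving when $\theta<48/95$. Bettin and Chandee \cite[Cor.~1]{BC} extended this to $\theta<20/39$. Both results rest on bounds for sums of Kloosterman fractions, which have since been improved by Dong, Robles and Zeindler \cite{DRZ} and by Pascadi \cite{Pascadi}. The exponents remain close to $1/2$. For instance, in the related problem of the twisted second moment of the zeta function, Pascadi reaches $0.532$, while a conjecture of Bettin, Chandee and Radziwi\l\l\ \cite{BCR} would give every exponent below $1$.

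Over $\FF_q[T]$ we reach every exponent below $1$ in \eqref{eq:corr}. The field stays fixed as $n$ grows, although the estimate is also uniform in $q$.

\begin{theorem}\label{thm:corr}
Let $0<\eta<1$. There are $\delta>0$, $q_0$ and $n_0$, depending only on $\eta$, with the following property. Let $q\ge q_0$, $n\ge n_0$ and $m,m'\le(1-\eta)n$, and let $\Delta\ne0$ have degree at most $\delta n$. Then for all $\alpha\colon\M_m\to\mathbb C$ and $\beta\colon\M_{m'}\to\mathbb C$,
\[
\Big|\EE_{f\in\M_n}(1*\alpha)(f)\,(1*\beta)(f+\Delta)-\sum_{\gcd(b,d)\mid\Delta}\frac{\alpha(b)\beta(d)}{|\operatorname{lcm}(b,d)|}\Big|\le q^{-\delta n}\|\alpha\|\,\|\beta\|.
\]
\end{theorem}

Since $\beta$ is arbitrary, it can carry the signs of the error terms in arithmetic progressions. For $F\colon\M_n\to\mathbb C$ set
\[
\Disc(F;\theta,\Delta)=\sum_{\substack{\deg d\le\theta n\\ \gcd(d,\Delta)=1}}\Big|\sum_{f\equiv\Delta\bmod d}F(f)-\frac1{\phi(d)}\sum_{\gcd(f,d)=1}F(f)\Big|.
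\]
The Elliott--Halberstam problem for $F$ in the class $\Delta$ is to show that this is much smaller than $q^n$ for every $\theta<1$. A \emph{factorization function}, in the sense of Rodgers \cite{Rodgers}, is a function whose value at $\prod P_i^{e_i}$ depends only on the multiset of pairs $(\deg P_i,e_i)$, called the factorization type.

\begin{theorem}\label{thm:EH}
Let $0<\theta<1$. There are $\delta>0$, $q_0$ and $n_0$, depending only on $\theta$, such that
\[
\Disc(F;\theta,\Delta)\le q^{(1-\delta)n}\max_{\M_n}|F|
\]
for all $q\ge q_0$ and $n\ge n_0$, every $\Delta\neq0$ of degree at most $\delta n$, and every factorization function $F$ on $\M_n$.
\end{theorem}

Neither $q_0$ nor $\delta$ depends on $F$. One field therefore serves for all the functions $d_k$ at once, and for the polynomials whose prime factors have degree at most $n/u$, for every fixed $u$.

\subsection{Factorization functions and previous work}
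Gorodetsky and Sawin \cite{GS} studied shifted correlations of general factorization functions for fixed $n$ as $q\to\infty$, and found the term of order $1/q$. For fixed $q$, Sawin and Shusterman \cite{SS} proved the twin prime conjecture when $q$ is a large power of an odd prime. Gou, Wang and Xu \cite{GWX} have extended this to all odd $q>10^{200}$. These two results use special properties of the M\"obius function $\mu$.

In arithmetic progressions, Gorodetsky \cite{Gor} treated all factorization functions for $\theta<1/2$. Sawin \cite[Thms.~1.1--1.3]{Sawin} reached every $\theta<1$ for $\mu$, $\Lambda$ and $d_k$, with $q$ large in terms of $\theta$ and $k$. His bounds hold for each squarefree modulus and each invertible class, so for those functions and moduli they are stronger than Theorem~\ref{thm:EH}. They depend on the Betti numbers of a sheaf attached to $F$, which are too large for general $F$. Accordingly, his bound on the total variation of the factorization type \cite[Thm.~1.8]{Sawin} does not tend to $0$ when $q$ is fixed. Arbitrary coefficients are attached to no sheaf of controlled complexity.

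Over the integers, Fouvry and Radziwi\l\l\ \cite{FR} used Kloosterman fractions to show that very unbalanced convolutions have any level below $17/33$. See \cite{DRZ,Pascadi} for improvements.

\subsection{Main results}\label{sec:main}
Join $b\in\M_m$ to $d\in\M_{m'}$ once for each $f\in\M_n$ with $b\mid f$ and $d\mid f+\Delta$. Theorem~\ref{thm:corr} concerns the spectrum of this graph, which we study by counting closed walks. The coefficients $\alpha$ and $\beta$ play no part in that count.

Put $K=2\lceil500\eta^{-2}\rceil$. Indices $i$ run over $\mathbb Z/K\mathbb Z$, with $m_i=m$ for even $i$ and $m_i=m'$ for odd $i$. Fix $e_1,e_2\ge0$. Let $X_n$ be the variety over $\FF_q$ whose points consist of
\begin{itemize}
\item a scalar $\tau\ne0$, monic polynomials $h,g$ of degrees $e_1,e_2$, and a polynomial $r$ of degree $<e_2$;
\item monic polynomials $s_i,a_i,c_i$ of degrees $m_i$, $n-m_i$, $n-m_{i+1}$, with $\gcd(s_i,h)=1$;
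\end{itemize}
subject to
\begin{equation}\label{eq:walk}
c_is_{i+1}-a_is_i=(-1)^i\tau h,\qquad
a_is_i\equiv\begin{cases}r\bmod g&(i\text{ even}),\\ r+\tau h\bmod g&(i\text{ odd}).\end{cases}
\end{equation}
The $s_i$ are the vertices of a closed walk for the shift $\Delta=\tau h$. The congruence is needed in the applications. Put $N=\sum_i(n-m_i)$.

\begin{theorem}\label{thm:stab}
There are $\varepsilon>0$ and $n_0$, depending only on $\eta$, with the following property. If $n\ge n_0$, $m,m'\le(1-\eta)n$ and $e_1+e_2\le\varepsilon n$, then for every $q$ there are Frobenius-equivariant isomorphisms
\[
H^{k+2K}_c(X_{n+1},\Ql)\cong H^k_c(X_n,\Ql)(-K)\qquad(k>2N-\varepsilon n).
\]
\end{theorem}

From this we obtain Theorem~\ref{thm:corr} with a congruence condition on $f$.

\begin{theorem}\label{thm:main}
Let $0<\eta<1$. There are $\delta>0$, $q_0$ and $n_0$, depending only on $\eta$, with the following property. Let $q,n,m,m',\Delta,\alpha,\beta$ be as in Theorem~\ref{thm:corr}, let $g$ be monic of degree at most $\delta n$, and let $r\in\FF_q[T]$. Then the function
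\[
F(f)=\indic_{f\equiv r\bmod g}\,(1*\alpha)(f)\,(1*\beta)(f+\Delta)
\]
satisfies $|\EE_{\M_n}F-\Eh F|\le q^{-\delta n}\|\alpha\|\,\|\beta\|$.
\end{theorem}

Theorem~\ref{thm:stab} allows us to increase $n$, with $m$ and $m'$ fixed, until the Chinese Remainder Theorem applies. Its proof has three steps.

First, rescaling $T$ transfers the cohomology of $X_n$ to the fiber $\tau=0$, where \eqref{eq:walk} says that various polynomials share roots. This fiber has many components. We adjoin the coordinates $\tau^{\kappa_i}/\Res(s_{i+1},a_ih)$, for suitable $\kappa_i$. This does not change $X_n$, and it discards the components on which $a_i$ and $c_i$ have no long common factor $x_i$.

Second, Artin's vanishing theorem and a dimension count allow us to ignore the points at which many roots collide.

Third, at the remaining points the $x_i$ matter only through their residues modulo a polynomial of small degree, and through one equation for each root common to all the $s_i$. These equations produce short Kloosterman sums. Once those are bounded, we can pass from $n$ to $n+1$ by letting one more root of each $x_i$ enter from infinity.

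Several ingredients have precedents. High traces of divisibility graphs are used by Helfgott and Radziwi\l\l\ \cite{HR} and in \cite{OAI}, where the multipliers are built from small primes and the savings are logarithmic. Stabilization by adding roots at infinity appears in Segal \cite{Segal}, and its use for counting points follows Ellenberg, Venkatesh and Westerland \cite{EVW}. The first two steps were suggested by Sawin's use of scaling and perversity \cite{SawinMDS} and by the vanishing lines of Galatius, Kupers and Randal-Williams \cite{GKRW}. Lemma~\ref{lem:kloos} is close to results of Sawin and Shusterman \cite{SSshort}. Averaging over scalar multiples of the shift appears in \cite{GS}, and equations of low degree are used to bound Betti numbers in \cite{GWX}.

\subsection{Further results}
Bombieri, Friedlander and Iwaniec \cite[Conj.~1]{BFI} conjectured that general convolutions have every level of distribution below $1$. We prove a function field form of this when one of the two factors is a factorization function.

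\begin{theorem}\label{thm:GEH}
Let $0<\theta,\eta<1$. There are $\delta>0$, $q_0$ and $n_0$, depending only on $\theta$ and $\eta$, with the following property. Let $q\ge q_0$, $n\ge n_0$ and $\eta n\le l\le n$. Let $\alpha$ be a factorization function on $\M_l$ and let $\beta$ be any function on $\M_{n-l}$, both bounded by $1$. Then for every $\Delta\ne0$ of degree at most $\delta n$,
\[
\Disc(\alpha*\beta;\theta,\Delta)\le q^{(1-\delta)n}.
\]
\end{theorem}

Proposition~\ref{prop:short} treats unbalanced convolutions in which neither factor need be a factorization function.

We can also correlate $d_k$ with any factorization function. In a factorization $f_1\cdots f_k$ of an element of $\M_n$, remove the first factor of largest degree. This gives $d_k=1*\gamma_{k,n}$ on $\M_n$, where $\gamma_{k,n}(d)$ counts the possible positions of the removed factor together with the possible remaining factors, of product $d$.

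\begin{corollary}\label{cor:dk}
Let $k\ge2$. There is $\delta>0$ such that, for $q$ and $n$ large in terms of $k$, for $\Delta\in\FF_q^\times$, and for every factorization function $F$,
\[
\Big|\sum_{f\in\M_n}F(f)d_k(f+\Delta)-\sum_d\frac{\gamma_{k,n}(d)}{\phi(d)}\sum_{\substack{f\in\M_n\\ \gcd(f,d)=1}}F(f)\Big|\le q^{(1-\delta)n}\max_{\M_n}|F|.
\]
\end{corollary}

\subsection{Discussion}
These results fall short of the full Elliott--Halberstam conjectures in several ways. The threshold $q_0$ grows as $\theta\to1$, and we prove nothing for small $q$. The residue class is the same for all moduli and has small degree. Theorem~\ref{thm:GEH} does not cover two arbitrary factors of comparable length. That case leads to walks whose shifts vary and have large degree, and the first step above then fails to produce the factors $x_i$. We have not tried to optimize $\delta$ or $q_0$.

\section{Preliminaries}
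\subsection{Cohomology}\label{sec:coh}
Fix a prime $\ell\nmid q$ and put $\kk=\overline{\FF}_q$. Cohomology is taken over $\kk$. We say that a constructible complex $\cF$ has \emph{perverse degree} at most $d$ if its $k$-th cohomology sheaf is supported in dimension at most $d-k$, for each $k$. We use the following standard facts.

\begin{enumerate}
\item[(C1)] The constant sheaf on a variety of dimension $d$ has perverse degree at most $d$. Perverse degree does not increase under restriction, or under $Rj_*$ for an affine open immersion $j$. It increases by at most $K$ under $R\pi_!$ if the fibers of $\pi$ have dimension at most $K$. A constructible sheaf on an affine variety of dimension $d$ has no ordinary cohomology above degree $d$. See \cite[\S\S4.1--4.2]{BBD}.
\item[(C2)] If $\cF$ has perverse degree at most $d$ and is supported in dimension at most $d'$, then $H^k_c(\cF)=0$ for $k>d+d'$. This follows from the hypercohomology spectral sequence.
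\item[(C3)] Let $\Gm$ act linearly on an affine space with positive weights, let $V$ be a stable closed subvariety, and let $\cF$ be an equivariant complex on $V$. Then $R\Gamma_c(V,\cF)$ is the costalk of $\cF$ at the origin \cite{Braden,Richarz}.
\item[(C4)] If $V\subseteq\Aff^a$ is defined by $b$ equations of degree at most $2$, its compactly supported Betti numbers sum to at most $3\cdot4^{a+b}$ \cite[Thm.~12]{Katz}. If $V$ is defined over $\FF_q$, the eigenvalues of Frobenius on $H_c^k(V,\Ql)$ have absolute value at most $q^{k/2}$ \cite{Deligne}.
\end{enumerate}

Vanishing of $H^k_c$ for $k>a$ can be checked on the strata of a stratification. If it holds on each fiber of a map to a base of dimension $b$, then it holds on the total space for $k>a+2b$.

\subsection{Expansions of factorization functions}
Let $\pi_{u,v}$ be the indicator function of $\{P^v:P\text{ prime},\ \deg P=u\}$, which is supported in degree $uv$. A \emph{basic function} is a convolution product
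\[
\prod_{u,v}\frac{\pi_{u,v}^{*k_{u,v}}}{v^{k_{u,v}}\,k_{u,v}!}.
\]
If its factors are divided into two groups, a basic function is the convolution of the two corresponding basic functions times a scalar in $(0,1]$.

\begin{lemma}\label{lem:basic}
Basic functions take values in $[0,1]$. There is an absolute constant $C$ such that the following hold for $l\le n$ and every factorization function $\alpha$ on $\M_l$ with $|\alpha|\le1$.
\begin{enumerate}
\item It is a linear combination of basic functions, with coefficients whose absolute values sum to at most $C^n$.
\item We have $|\sum_a\alpha(a)\chi(a)|\le C^nq^{3l/4}$ for every non-principal Dirichlet character $\chi$ to a modulus of degree at most $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $u$, regard the primes of degree $u$ as a set of variables. In the usual notation for symmetric functions, a basic function is a product over $u$ of functions $p_\mu/z_\mu$. The identity $\sum_{\mu\vdash k}p_\mu/z_\mu=h_k$ gives the first claim.

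The indicator of a factorization type is a product over $u$ of monomial functions $m_\lambda$. The coefficient of $p_\mu/z_\mu$ in $m_\lambda$ equals that of $h_\lambda$ in $p_\mu$. By Newton's identities its absolute value is at most $2^{|\lambda|}$. There are at most exponentially many types and basic functions in degree $l$, so (1) follows.

The Riemann Hypothesis gives $|\sum\pi_{u,1}\chi|\le2nq^{u/2}$, and trivially $|\sum\pi_{u,v}\chi|\le q^{uv/2}$ for $v\ge2$. The character sum of a basic function is thus at most
\[
q^{3l/4}\prod_u\frac{(2nq^{-u/4})^{k_{u,1}}}{k_{u,1}!}\le q^{3l/4}\exp\Big(2n\sum_{u\ge1}q^{-u/4}\Big).
\]
With (1), this gives (2).
\end{proof}

\section{Proof of Theorem~\ref{thm:stab}}
In this section, implied constants depend only on $\eta$. Put
\[
e=e_1+e_2,\qquad j_i=n-m_i,\qquad \kappa_i=\lfloor(1-\eta/2)j_i\rfloor,\qquad w=\lfloor\eta^2n/4\rfloor.
\]
We take $n$ large and $e/n$ small. Then
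\begin{equation}\label{eq:numerics}
j_i-\kappa_i\ge2w,\qquad \frac{4n}{w}\le\frac K2,\qquad \frac K2\Big(\frac w2-3\Big)\ge11n.
\end{equation}

\subsection{Identities}
Let $L=(L_i)$, where each $L_i$ is a point or a line in $\Aff^2\setminus\{0\}$, defined over $\FF_q$. Let $V^L$ be the variety of solutions of \eqref{eq:walk} with $g,h,r,s_i$ of the same shape as before, and with
\[
\deg a_i\le j_i+1,\qquad \deg c_i\le j_{i+1}+1.
\]
We require the \emph{top coefficients} of $a_i$, those of $T^{j_i+1}$ and $T^{j_i}$, to form a point of $L_i$. We allow $\tau=0$ and impose no coprimality. Write $V_0^L$ for the fiber $\tau=0$.

Let $\pi\colon\widetilde V^L\to V^L$ be obtained by adjoining coordinates $\rho_i$ with
\begin{equation}\label{eq:rho}
\rho_i\Res(s_{i+1},a_ih)=\tau^{\kappa_i}.
\end{equation}
Here $\Res(s,a)$ is the product of the values of $a$ at the roots of the monic polynomial $s$. Let $\jmath$ be the inclusion of the open set $\tau\neq0$ in $\widetilde V^L$, and put
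\[
\cF^L=(R\pi_!R\jmath_*\Ql)|_{V_0^L}.
\]
Define $L^0$ by $L^0_i=\{(0,1)\}$ and $L^1$ by $L_i^1=\{(1,*)\}$. The open set $\tau\ne0$ in $\widetilde V^{L^0}$ is $X_n$, since $\gcd(s_{i+1},a_i)$ divides $h$ when $\tau\ne0$. In the same way $L^1$ gives $X_{n+1}$.

\begin{lemma}\label{lem:contract}
For $t=0,1$ we have $H^k_c(V_0^{L^t},\cF^{L^t})\cong H_c^{k+1}(X_{n+t},\Ql)$.
\end{lemma}
\begin{proof}
Give the coefficient of $T^a$ in a monic polynomial of degree $b$ the weight $b-a$, and the coefficient of $T^a$ in $r$ the weight $n+t-a$. Give $\tau$ the weight $n+t-e_1$. The equations are homogeneous if $\rho_i$ has weight
\[
\kappa_i(n+t-e_1)-m_{i+1}(j_i+t+e_1)\ge\eta^2n^2/2-O(n(e+1))>0.
\]
The complex $R\jmath_*\Ql$ has zero costalk at the origin, so it has no compactly supported cohomology by (C3). Now use the long exact sequence for the open set $\tau\ne0$ and its complement.
\end{proof}

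Take the closure of the set $\tau\neq0$ in $\widetilde V^L$, intersect it with $\tau=0$, and let $Y^L\subseteq V^L_0$ be the image. The stalks of $\cF^L$ vanish outside $Y^L$. Write $f_i=a_is_i$, which equals $c_is_{i+1}$ on $V^L_0$.

\begin{lemma}\label{lem:limit}
At every point of $Y^L$ the following hold.
\begin{enumerate}
\item At most $\kappa_i$ roots of $a_i$, counted with multiplicity, fail to be roots of $c_ih$.
\item The rational function $h\,(\prod_ia_i)\sum_i(-1)^i/f_i$ is a polynomial.
\end{enumerate}
\end{lemma}
\begin{proof}
The point is the reduction of a point of $\widetilde V^L$ over a valuation ring, with $\tau\ne0$ and algebraically closed fraction field. A root counted in (1) lifts to an integral root $\zeta$ of $a_i$ at which $c_i$ and $h$ are units. By \eqref{eq:walk}, $s_{i+1}(\zeta)$ is $\tau$ times a unit. The product of these values divides $\Res(s_{i+1},a_ih)$, which divides $\tau^{\kappa_i}$. This gives (1).

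Multiplying the equations \eqref{eq:walk} around the cycle, we find
\[
\frac{\prod_ic_i-\prod_ia_i}{\tau}=\frac{\prod_ia_i}{\tau}\Big(\prod_i\Big(1+\frac{(-1)^i\tau h}{f_i}\Big)-1\Big).
\]
The left side is a polynomial. Each $f_i$ has non-zero reduction, so the right side is integral for the Gauss valuation and reduces to the function in (2).
\end{proof}

We also need a crude bound, valid for every $L$. Given $\tau\neq0$, $g,h,r,s_0$ and all the $a_i$, the equations \eqref{eq:walk} leave finitely many choices for $s_1,s_2,\dots$ in turn, and these determine the $c_i$. Hence, by (C1),
\begin{equation}\label{eq:crude}
\cF^L\text{ has perverse degree at most }N+n+O(e+1).
\end{equation}

\subsection{Estimates}
Fix a point of $V_0^L$. Call $z\in\kk$ \emph{special} if it is a root of $gh\prod_is_i$, and put
\[
A_z=\ord_z\Big(gh\prod_ia_i\Big),\qquad S_z=\min_i\ord_zs_i.
\]
Following the relations $s_{i+1}\mid a_is_i$ from an index at which the minimum is attained, we get
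\begin{equation}\label{eq:orders}
S_z\le\ord_zf_i\le A_z+S_z.
\end{equation}
We have $\sum_zS_z\le n$, and also $\prod_i a_i=\prod_i c_i$.

A special point is \emph{ordinary} if it is not a root of $gh$ and $A_z+S_z=1$. There are two kinds.
\begin{itemize}
\item An \emph{arc} is a simple root of $a_i,s_{i+1},\dots,s_{i'},c_{i'}$ for some $i\ne i'$, and is not a root of any other $a$, $s$ or $c$.
\item A \emph{loop} is a simple root of every $s_i$, and is not a root of any $a_i$ or $c_i$.
\end{itemize}
All other special points are \emph{bad}. The \emph{size} of our point of $V_0^L$ is $\sum_{z\text{ bad}}(A_z+S_z)$. Under specialization, bad points remain finite and bad, and $A_z+S_z$ is superadditive when points merge. So the size is upper semicontinuous.

Stratify $V_0^L$ by the orders of vanishing of $g,h,s_i,a_i,c_i$ at the special points. Let $x_i$ be the quotient of $a_i$ by its monic part supported at the special points. A point of a stratum is determined by $r$, the positions of the special points, and the $x_i$. We write $f_i=x_iF_i$, where $F_i$ depends only on those positions. Put
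\[
\gamma_1=\sum_{z\text{ special}}(A_z-1)_+,\qquad Z_0=\{z\text{ special}:A_z=0\}.
\]
If we ignore the congruences modulo $g$, the number of parameters of the stratum is at most
\begin{equation}\label{eq:ambient}
N-\gamma_1+|Z_0|+O(e+1),\qquad\text{where }|Z_0|\le n.
\end{equation}

\begin{proposition}\label{prop:dim}
Let $L=L^0$ or $L^1$, and let $0\le B\le w$. The points of $Y^L$ of size at least $B$ form a set of dimension at most $N-B/(20K)+O(e+1)$.
\end{proposition}
\begin{proof}
We work in one stratum. Put $\gamma_2=\sum_z(S_z-\max(A_z,1))_+$. Let $\gamma_3$ be the number of points with $A_z=S_z=1$ that are not roots of $gh$. Separating the cases $A_z\ge2$, then $S_z\geq2$, then the rest, shows that
\begin{equation}\label{eq:size}
\text{size}\le4(\gamma_1+\gamma_2)+2\gamma_3+2e.
\end{equation}
By \eqref{eq:ambient} we may assume $\gamma_1\le2n$. We may also assume that the stratum meets $Y^L$.

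\emph{Most $x_i$ are long.} Suppose that a special point $z$ is a root of both $a_i$ and $c_ih$. We claim $A_z\ge2$. This is clear if $z$ is a root of $gh$. Otherwise, $A_z=1$ would force all the $s_{i'}$ to have the same order $S_z\geq1$ at $z$. Then $f_i$ would have order $S_z+1$ and every other $f_{i'}$ order $S_z$, contradicting Lemma~\ref{lem:limit}(2).

Since $\sum_{A_z\ge2}A_z\le2\gamma_1$, Lemma~\ref{lem:limit}(1) now gives $\sum_i(2w-\deg x_i)_+\le2\gamma_1$. By \eqref{eq:numerics}, at least $K/2$ of the $x_i$ have degree at least $w$. If $\gamma_1\le w/2$, all of them do.

\emph{First bound.} Fix the special points. With $\mathcal O_z$ the local ring at $z$, consider
\[
E=\bigoplus_{S_z>A_z}(T-z)^{-A_z-S_z}\mathcal O_z\big/(T-z)^{-A_z}\mathcal O_z,\qquad\dim E\le n.
\]
Let $E_0\subseteq E$ be the subspace with pole order at most $S_z$ at each $z$. It has dimension $\gamma_2+|Z_0|$. By Lemma~\ref{lem:limit}(2), the map
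\[
(x_i)\longmapsto\sum_i\frac{(-1)^i}{x_iF_i}\in E
\]
vanishes on $Y^L$.

Suppose the image of its differential does not contain $E_0$. Then some linear form $\xi$ on $E$, non-zero on $E_0$, satisfies $\xi(y/(x_i^2F_i))=0$ for all $i$ and all $y$ with $\deg y<\deg x_i$. Each form $y\mapsto\xi(y/F_i)$ is non-zero, by \eqref{eq:orders}. For fixed $\xi$, Lemma~\ref{lem:critical} confines each long $x_i$ to a set of codimension at least $w/2-3$. As $\xi$ varies, such tuples $(x_i)$ fill a set of codimension at least $10n$, by \eqref{eq:numerics}. This set is negligible.

Elsewhere the differential has rank at least $\dim E_0$. By \eqref{eq:ambient}, the part of $Y^L$ in the stratum has dimension at most
\begin{equation}\label{eq:first}
N-\gamma_1-\gamma_2+O(e+1).
\end{equation}

\emph{Second bound.} Suppose $\gamma_1\le w/2$. Each point counted by $\gamma_3$ is a double root of some $f_i$. Choose an index $i_0$ and a set $Z_1$ of $\min(w,\lceil\gamma_3/K\rceil)$ such points that are double roots of $f_{i_0}$. Map $(x_i)$ to $\kk^{Z_0\cup Z_1}$ by taking, in $\sum_i(-1)^i/f_i$, the coefficient of $(T-z)^{-1}$ for $z\in Z_0$ and of $(T-z)^{-2}$ for $z\in Z_1$. This map also vanishes on $Y^L$.

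A non-zero linear form annihilating the image of its differential cannot be supported on $Z_1$, because the values of $x_{i_0}$ on $Z_1$ can be varied independently. It is therefore non-zero on $Z_0$, and induces a non-zero form for every $i$. As before, Lemma~\ref{lem:critical} shows that the differential is surjective outside codimension $10n$. This gives the dimension bound
\begin{equation}\label{eq:second}
N-\min(w,\gamma_3/K)+O(e+1).
\end{equation}

If $B\le4e$, the proposition follows from \eqref{eq:first}. If $B>4e$, then \eqref{eq:size} shows that either $\gamma_1+\gamma_2\ge B/16$ and \eqref{eq:first} suffices, or else $\gamma_1\le w/2$ and $\gamma_3\ge B/8$, and \eqref{eq:second} suffices.
\end{proof}

From now on $B=\lfloor\varepsilon_1n\rfloor$, where $\varepsilon_1>0$ is small in terms of $\eta$, and $e\le B$. Let $O^L\subseteq V_0^L$ be the open set of points of size at most $B$.

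\begin{corollary}\label{cor:cut}
For $t=0,1$ and $k>2N-B/(20K)+O(e+1)$ we have $H_c^k(O^{L^t},\cF^{L^t})\cong H_c^{k+1}(X_{n+t},\Ql)$.
\end{corollary}
\begin{proof}
Each irreducible component of $X_{n+t}$ is stable under $\Gm$. Its closure contains the origin, so it meets $\tau=0$ in codimension one. The case $B=0$ of Proposition~\ref{prop:dim} gives $\dim X_{n+t}\le N+O(e+1)$. By (C1), $\cF^{L^t}$ has perverse degree at most $N+O(e+1)$. Apply (C2) and Proposition~\ref{prop:dim} to the complement of $O^{L^t}$, and use Lemma~\ref{lem:contract}.
\end{proof}

\subsection{Local structure}
Let $L$ be arbitrary and let $\Sigma\subseteq O^L$ be a stratum. On $\Sigma$ we factor
\begin{equation}\label{eq:factor}
s_i=s_i^\flat s_i^\natural,\qquad a_i=x_ia_i^\flat a_i^\natural,\qquad c_i=x_i'c_i^\flat c_i^\natural.
\end{equation}
The monic factors marked $\flat$ carry the bad points, those marked $\natural$ carry the ordinary points, and $x_i'=x_i$. If $\deg a_i^\natural>\kappa_i$ for some $i$, then $\cF^L$ vanishes on $\Sigma$ by Lemma~\ref{lem:limit}(1), as does $\cF^{L'}$ for any $L'\subseteq L$. We discard such strata. Put
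\[
G=gh\prod_is_i^\flat c_i^\flat,\qquad d_i=j_i-\deg(a_i^\flat a_i^\natural)-\deg G.
\]
Then $\deg G=O(B)$ and $d_i\ge2w-O(B)\ge w$. Adding $Gy$ to $x_i$, with $\deg y<d_i$, changes neither $x_i\bmod G$ nor the top coefficients of $a_i$.

Let $\nu\le n$ be the number of loops. By Lemma~\ref{lem:limit}(2), the vector
\[
\Phi=\Big(\sum_i\frac{(-1)^i}{x_i(z)F_i'(z)}\Big)_{z\text{ a loop}}\in\kk^\nu
\]
vanishes on $Y^L$. Call a point of $\Sigma$ \emph{critical} if the differential of $\Phi$ along the directions $(Gy_i)$, $\deg y_i<d_i$, is not surjective. This is a closed condition. Lemma~\ref{lem:critical} applies to every $x_i$, just as in the proof of Proposition~\ref{prop:dim}, and gives codimension at least $10n$. With \eqref{eq:ambient} we conclude that
\begin{equation}\label{eq:critical}
\text{the critical points form a set of dimension at most }N-8n.
\end{equation}

\begin{proposition}\label{prop:local}
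There is a complex $\cH$ on $\Sigma$, concentrated in degrees $O(B)$, with the following properties.
\begin{enumerate}
\item It is constant on each subset on which $r$, the special points and the residues $x_i\bmod G$ are fixed.
\item Away from the critical points, $\cF^L|_\Sigma$ is the extension by zero of $\cH|_{\Phi=0}$.
\end{enumerate}
Moreover, if $L'_i\subseteq L_i$ for all $i$, the base change map $\cF^L|_{V_0^{L'}}\to\cF^{L'}$ is an isomorphism at the non-critical points of $\Sigma\cap V_0^{L'}$.
\end{proposition}
\begin{proof}
Let $U$ parametrize points of $V^L$ together with factorizations \eqref{eq:factor}, in which the monic factors have the same degrees as on $\Sigma$. We require any two of these factors, or of $g$ and $h$, to be coprime if they are coprime everywhere on $\Sigma$. By Hensel's lemma $U$ is \'etale over $V^L$, and $\Sigma$ lifts to $U$. Let $u_i$ be the remainder of $x_ia_i^\natural s_i^\natural$ modulo $G$.

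The first equation in \eqref{eq:walk} determines $x'_i$, and is equivalent to the two congruences
\begin{align}
a_i^\flat s_i^\flat u_i+(-1)^i\tau h&\equiv0\bmod c_i^\flat s_{i+1}^\flat,\label{eq:badeq}\\
a_is_i+(-1)^i\tau h&\equiv0\bmod c_i^\natural s_{i+1}^\natural.\label{eq:ordeq}
\end{align}
Let $\mathbb B$ be the affine space with coordinates $\tau,g,h,r$, the $\flat$ factors and the $u_i$. It has dimension $O(B)$. The congruences \eqref{eq:badeq} and the congruences modulo $g$ involve only these coordinates. They define a subvariety $Z\subseteq\mathbb B$, and we have a map $\varphi\colon U\to Z$.

On $U$, the polynomials $c_i$ and $h$ are invertible modulo $a_i^\natural$. Reducing \eqref{eq:walk} modulo $a_i^\natural$ shows that $\Res(s_{i+1},a_i^\natural)$ is a unit times $\tau^{\deg a_i^\natural}$. After multiplying $\rho_i$ by a unit, \eqref{eq:rho} becomes
\[
\rho_i\,\tau^{\deg a_i^\natural}\Res(s^\flat_{i+1},a_i^\flat h)=\tau^{\kappa_i}.
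\]
So over $U$, the map $\pi$ is pulled back from a map $\pi_Z\colon\widetilde Z\to Z$. Let $\jmath_Z$ be the inclusion of $\tau\ne0$ in $\widetilde Z$, and let $\cH$ be the restriction to $\Sigma$ of $\varphi^*R\pi_{Z!}R\jmath_{Z*}\Ql$. It lies in degrees $O(B)$, it satisfies (1), and there is a base change map $\cH\to\cF^L|_\Sigma$. The target vanishes where $\Phi\ne0$. We must show that the map is an isomorphism at a non-critical point with $\Phi=0$.

Near that point, use the roots of the $\natural$ factors as \'etale coordinates. Let $z$ be an ordinary root of $f_i$. Let $\zeta_i$ and $\zeta_i'$ be the roots near $z$ of $a_i^\natural s_i^\natural$ and $c_i^\natural s_{i+1}^\natural$. Then \eqref{eq:ordeq} consists of the equations
\begin{equation}\label{eq:roots}
\zeta'_i-\zeta_i=-\tau\,\frac{(-1)^ih(\zeta'_i)}{v_i},\qquad v_i=\frac{a_is_i}{T-\zeta_i}\Big|_{T=\zeta_i'},
\end{equation}
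where $v_i$ is a unit, equal to $f_i'(z)$ on $\Sigma$. For an arc, the left sides are independent linear forms in the roots. For a loop, their only relation is that they sum to zero. For each loop, replace one of the $K$ equations by
\begin{equation}\label{eq:closing}
\sum_i(-1)^ih(\zeta_i')/v_i=0.
\end{equation}
This cuts out a closed subvariety $U'\subseteq U$ with the same locus $\tau\ne0$, so $\cF^L$ may be computed on $U'$. On $\Sigma$, the left side of \eqref{eq:closing} is $h(z)$ times the corresponding coordinate of $\Phi$.

Let $W$ be the variety with coordinates $\tau,g,h,r$, the $\flat$ factors, the roots and the $x_i$, subject only to the conditions $L_i$ and the modified equations \eqref{eq:roots}, \eqref{eq:closing}. Near our point, $U'=W\times_{\mathbb B}Z$. We claim that $W\to\mathbb B$ is smooth there. Hold $\tau=0$, $g,h,r$ and the $\flat$ factors fixed. The remaining equations \eqref{eq:roots} are then independent linear forms in the roots alone. The $u_i$ and the functions \eqref{eq:closing} have independent differentials along those variations of the $x_i$ that fix the top coefficients. Indeed, variations of degree $<\deg G$ move the $u_i$ freely, and the variations $Gy_i$ fix the $u_i$ and move $\Phi$ freely. The Jacobian criterion proves the claim.

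Thus $U'\to Z$ is smooth, and (2) follows from smooth and proper base change. The variations used fix the top coefficients, so the same argument applies to $L'$ with the same $Z$. This proves the last assertion.
\end{proof}

\subsection{Moving the top coefficients}
\begin{proposition}\label{prop:gysin}
Suppose that $L'$ and $L$ agree except at one index $i_0$, where $L_{i_0}$ is a line and $L'_{i_0}$ is a point of it. Then for $k>2N-w/3$ there are Frobenius-equivariant isomorphisms
\[
H_c^k(O^{L'},\cF^{L'})(-1)\cong H_c^{k+2}(O^L,\cF^L).
\]
\end{proposition}
\begin{proof}
Let $\cN$ be the derived direct image on the line $L_{i_0}$ of the constant sheaf on $L_{i_0}\setminus L'_{i_0}$. It lies in degrees $0$ and $1$, and $H_c^*(L_{i_0},\cN)=0$. Pull back the Gysin triangle
\[
\Ql|_{L'_{i_0}}(-1)[-2]\to\Ql\to\cN
\]
to $O^L$ and tensor it with $\cF^L$.

By \eqref{eq:crude}, \eqref{eq:critical} and (C2), the critical points contribute only in degrees below $2N-n$ to the cohomology of $\cF^L$, $\cF^{L'}$ and $\cF^L\otimes\cN$. The same holds for $\cH\otimes\cN$, since $\cH$ lies in degrees $O(B)$. In view of Proposition~\ref{prop:local}, it is enough to prove for each stratum that
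\begin{equation}\label{eq:goal}
H_c^k(\Sigma\cap\{\Phi=0\},\cH\otimes\cN)=0\qquad(k>2N-w+O(B)).
\end{equation}

Fix $r$, the special points, the residues $x_i\bmod G$, and the top coefficients of $a_i$ for $i\ne i_0$. There are $\sum_i\deg a_i^\natural$ arcs, so these data range over a base of dimension at most
\begin{equation}\label{eq:base}
\sum_i\deg a_i^\natural+\nu+O(B).
\end{equation}
The fiber in $\Sigma$ is a product $\prod_iW_i^\circ$, and $\cH$ is constant on it. For $i\ne i_0$, the factor $W_i^\circ$ is a translate of $\{Gy:\deg y<d_i\}$ with the hyperplanes $x(z)=0$ removed, for all ordinary $z$. The factor $W_{i_0}^\circ$ is a family of such spaces over $L_{i_0}$. The polynomials in $W_i^\circ$ are non-zero and have degree at most $d_i+O(B)$.

Let $\cL_\psi$ be the Artin--Schreier sheaf of a non-trivial additive character. We detect $\Phi=0$ by integrating $\cL_\psi(\xi\cdot\Phi)$ over $\xi\in\Aff^\nu$, which raises cohomological degrees by $2\nu$. The vectors $\xi$ with exactly $s$ non-zero entries form a set of dimension $s$. For such a $\xi$, the phase is a sum over $i$ of functions $\sum_z\xi_{i,z}/x_i(z)$, each with exactly $s$ non-zero terms. By the K\"unneth formula and Lemma~\ref{lem:kloos}, these $\xi$ contribute in degrees at most
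\[
2\sum_id_i+2s-(K-1)\min(w,s)-(w-s)_++O(B).
\]
This is at most $2\sum_id_i-w+O(B)$. For $s\le w$ that follows from $K\ge4$, and for $w<s\le n$ it follows from \eqref{eq:numerics}.

Subtract $2\nu$ and add twice \eqref{eq:base}. Since $d_i+\deg a_i^\natural\le j_i$, we obtain \eqref{eq:goal}. We take $\varepsilon_1$ so small that the term $O(B)$ there is at most $w/2$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:stab}}
Change the $L_i$ one index at a time along the chain
\[
\{(0,1)\}\subset\{(*,1)\}\supset\{(1,1)\}\subset\{(1,*)\}.
\]
This leads from $L^0$ to $L^1$ in $3K$ steps. Proposition~\ref{prop:gysin} gives
\[
H_c^k(O^{L^0},\cF^{L^0})(-K)\cong H_c^{k+2K}(O^{L^1},\cF^{L^1})\qquad(k>2N-w/3).
\]
Combine this with Corollary~\ref{cor:cut}, and take $\varepsilon$ small in terms of $\varepsilon_1$ and $\eta$. The maps that give these isomorphisms are all defined over $\FF_q$. \qed

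\section{Proof of Theorem~\ref{thm:main}}
Implied constants again depend only on $\eta$. We may assume that $m,m'\ge\eta n/2$, since otherwise $m+m'+\deg g\le n$ and $\EE_{\M_n}F=\Eh F$.

\subsection{Fundamental identity}
Write $\Delta=\tau h$ with $h$ monic. Put $e_1=\deg h$, $e_2=\deg g$ and $e=e_1+e_2$. For $b\in\M_m$ and $d\in\M_{m'}$, both prime to $h$, set
\[
M_n(b,d)=q^{(m+m')/2}\,\EE_{f\in\M_n}\indic_{b\mid f}\,\indic_{d\mid f+\Delta}\,\indic_{f\equiv r\bmod g}.
\]
Set the other entries of the matrix $M_n$ to zero. Define $M_\infty$ in the same way using $\Eh$, so that $M_n=M_\infty$ for $n\ge m+m'+e_2$. Let $\|\cdot\|_p$ denote the Schatten $p$-norm. Expanding the trace of $(M_nM_n^*)^{K/2}$ gives
\begin{equation}\label{eq:trace}
\sum_{\tau,h,g,r}\|M_n\|_K^K=q^{-N}\#X_n(\FF_q).
\end{equation}

\begin{proposition}\label{prop:trace}
Under the hypotheses of Theorem~\ref{thm:stab}, and for $q$ large in terms of $\eta$,
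\[
\Big|\sum_{\tau,h,g,r}\big(\|M_n\|_K^K-\|M_\infty\|_K^K\big)\Big|\le q^{-\varepsilon n/4}.
\]
\end{proposition}
\begin{proof}
Adjoin to the coordinates of $X_n$ the inverse of $\tau$, the quotients in the congruences modulo $g$, and the B\'ezout coefficients of $s_i$ and $h$ of least degree. This presents $X_n$ by $O(n)$ equations of degree at most $2$ in $O(n)$ variables. By the trace formula, (C4) and Theorem~\ref{thm:stab}, the right side of \eqref{eq:trace} changes by at most $C^nq^{-\varepsilon n/2}$ when $n$ is replaced by $n+1$, where $C$ depends only on $\eta$. The hypotheses persist as $n$ increases, so we may sum these changes.
\end{proof}

\subsection{Estimates}
Proposition~\ref{prop:trace} compares the norms of $M_n$ and $M_\infty$. To compare the matrices themselves, we need the much easier case of periodic coefficients.

\begin{lemma}\label{lem:periodic}
Let $q\ge16$, let $Q$ be a monic multiple of $\Delta\ne0$, and let $W$ be a function on $(\FF_q[T]/Q)^4$ bounded by $1$. There is a number $\mathfrak S$, depending only on $W$ and $\Delta$, such that
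\[
q^{-n}\sum_{cd-ab=\Delta}W(a,b,c,d)=\mathfrak S+O(|Q|^5q^{-l/4}).
\]
Here $a,b,c,d$ run over monic polynomials of any prescribed degrees, all at least $l$, with $\deg ab=\deg cd=n>\deg\Delta$.
\end{lemma}
\begin{proof}
Let $\mathfrak S$ be the product of the local densities of $cd-ab=\Delta$, weighted by $W$. By symmetry we may assume that $d$ has the least degree, and that this degree is $l$. Write $d=d_1d_2$, where $d_2$ is the product of the primes that divide $d$ exactly once and do not divide $Q$.

For fixed $d$, the summand is a function of $(a,b)$ modulo $dQ$. It is the product of $\indic_{d_2\mid ab+\Delta}$ and a function modulo $d_1Q$ whose mean absolute value is at most $|Q|/|d_1|$. Expand it in additive characters. Only frequencies with numerators of degree $<\deg Q$ survive the averaging over $a$ and $b$, and there are at most $|Q|^2$ of them. By Weil's bound for Kloosterman sums, a non-zero frequency has coefficient at most
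\[
\frac{|Q|}{|d_1|}\cdot2^{\deg d_2}|Q|^{1/2}|d_2|^{-3/2}\le|Q|^{3/2}|d|^{-5/4}|d_1|^{1/4}.
\]
Since $\EE_{d\in\M_l}|d_1|^{1/4}\ll|Q|$, these frequencies contribute $O(|Q|^5q^{-l/4})$.

The zero frequency contributes $\EE_{d\in\M_l}\varrho(d)$, with
\[
\varrho(d)=\varrho_Q(d)\sum_{t\mid d,\ \gcd(t,Q)=1}\frac{\mu(t)}{|t|}.
\]
Here $|\varrho_Q|\le|Q|$. If $d_Q$ is the part of $d$ composed of primes dividing $Q$, then $\varrho_Q(d)$ depends only on $d_Q$ and on $d$ modulo $Qd_Q$. The terms with $\deg(Qd_Qt)\le l$ have the same mean over $\M_l$ as over the profinite completion of $\FF_q[T]$. The other terms contribute to either mean at most
\[
|Q|\sum_{|Qd_Qt|>q^l}|d_Q|^{-1}|t|^{-2}\ll|Q|^3q^{-l/2}.
\]
The profinite mean of $\varrho$ is $\mathfrak S$, as one sees by computing each local density with $d$ as the outer variable.
\end{proof}

\subsection{Conclusion of the proof}
Write $\langle A,A'\rangle=\operatorname{tr}(A^*A')$ for real matrices, and put $J(A)=(AA^*)^{K/2-1}A$. The Clarkson--McCarthy inequality \cite{McCarthy} states that
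\[
\Big\|\frac{A+A'}2\Big\|_K^K+\Big\|\frac{A-A'}2\Big\|_K^K\le\frac{\|A\|_K^K+\|A'\|_K^K}2.
\]
The function $\|\cdot\|_K^K$ is convex, with gradient $KJ$. Bounding the first term from below by the tangent at $A'=M_\infty$, we get
\begin{equation}\label{eq:convex}
2^{1-K}D^K\le\|M_n\|_K^K-\|M_\infty\|_K^K-K\langle M_n-M_\infty,J(M_\infty)\rangle,\qquad D=\|M_n-M_\infty\|_K.
\end{equation}

By the Chinese Remainder Theorem,
\[
M_\infty(b,d)=q^{-(m+m')/2}\,\indic_{\gcd(b,d)=1}\,\omega(b,d),
\]
where $0\le\omega\le1$, $\omega$ is periodic modulo $gh$, and $\omega$ vanishes unless $\gcd(bd,h)=1$. Let $R=\lfloor\varepsilon_2n\rfloor$, with $\varepsilon_2$ small, and assume $e\le R/100$. Define $M'$ by replacing $\indic_{\gcd(b,d)=1}$ with the sum of $\mu(t)$ over $t\mid\gcd(b,d)$ of degree at most $R$. Then
\[
\|M_\infty-M'\|_2^2\le\sum_{\deg t>R}3^{\deg t}|t|^{-2}\ll q^{-R/2}.
\]
Since $\|M_\infty\|_2\le1$ and $K\geq4$, H\"older's inequality gives $\|J(M_\infty)-J(M')\|_1\ll q^{-R/4}$.

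Both $M'$ and $J(M')$ are sums of $q^{O(R)}$ matrices $\lambda q^{-(m+m')/2}\indic_{b\in I}\indic_{d\in I'}$. Here $|\lambda|\le1$, and $I,I'$ are residue classes prime to $h$, to moduli of degree at most $2R$. Apply Lemma~\ref{lem:periodic} once in degree $n$ and once in a degree so large that the count is exact. Each such matrix then pairs with $M_n-M_\infty$ to give $O(q^{O(R)-\eta n/8})$. For small $\varepsilon_2$ it follows that
\[
\langle M_n-M_\infty,J(M_\infty)\rangle\ll q^{-R/4}(1+D).
\]

Insert this in \eqref{eq:convex} and absorb the term in $D$ by Young's inequality. Sum over the at most $q^{2e+1}$ choices of $\tau,h,g,r$, and use Proposition~\ref{prop:trace}. We obtain
\[
\sum_{\tau,h,g,r}D^K\ll q^{-\varepsilon n/4}+q^{2e+1-R/4}.
\]
Every term is non-negative, and $D$ bounds the operator norm of $M_n-M_\infty$. This proves the theorem when $\alpha$ and $\beta$ are supported on polynomials prime to $\Delta$.

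In general, only pairs for which $t_0=\gcd(b,d)$ divides $\Delta$ contribute. Put $t_1=\gcd(b/t_0,\Delta/t_0)$ and $t_2=\gcd(d/t_0,\Delta/t_0)$, which are coprime, and write
\[
b=t_0t_1b',\qquad d=t_0t_2d',\qquad\Delta=t_0t_1t_2\Delta'.
\]
Given $t_0,t_1,t_2$, the constraints are $\gcd(b',t_2\Delta')=\gcd(d',t_1\Delta')=\gcd(b',d')=1$. The conditions $b\mid f$ and $d\mid f+\Delta$ say that $f=t_0t_1t_2f'$ with $b'\mid f'$ and $d'\mid f'+\Delta'$. These make the third constraint automatic. The congruence on $f$ is either insoluble or a congruence on $f'$ modulo a divisor of $g$.

Apply the case already proved, with $\eta/2$ in place of $\eta$, to each of the at most $4^{\deg\Delta}$ triples. The factor $|t_0t_1t_2|^{-1}$ from the change of variable makes up for the change in the norms. Decreasing $\delta$ completes the proof. \qed

\section{Applications}
In this section $C$ denotes a constant depending at most on $\theta$ and $\eta$, which may change from line to line. A factor $C^n$ is harmless against a power saving when $q$ is large. We use freely that a polynomial $f$ of degree at most $n$ has at most $2^n$ divisors and satisfies $|f|/\phi(f)\le2^n$.

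\subsection{Proof of Theorem~\ref{thm:corr}}
Take $g=1$ in Theorem~\ref{thm:main}. \qed

\subsection{Two kinds of convolution}
We always write $\Disc$ as a sum over $d$ with coefficients $\gamma(d)$ in place of the absolute values. Here $|\gamma|\le1$, and $\gamma$ is supported on $d$ prime to $\Delta$ of degree at most $\theta n$.

\begin{proposition}\label{prop:smooth}
Let $0<\theta,\sigma<1$. There is $\delta>0$ such that, for $q$ and $n$ large in terms of $\theta$ and $\sigma$,
\[
\Disc(1_j*\beta;\theta,\Delta)\le q^{(1-\delta)n}
\]
whenever $\sigma n\le j\le n$, $\beta$ is bounded by $1$ on $\M_{n-j}$, and $\Delta\neq0$ has degree at most $\delta n$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:corr} with shift $-\Delta$, the terms with $f\equiv\Delta\bmod d$ contribute
\[
\sum_{\gcd(b,d)=1}\beta(b)\gamma(d)q^j/|d|
\]
up to a power saving. There are $q^j\phi(d)/|d|+O(2^n)$ elements of $\M_j$ prime to $d$. So the subtracted terms give the same sum, up to $O(C^nq^{n-j})$.
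\end{proof}

The next proof uses Linnik's dispersion method, in the unbalanced form of \cite{FR}.

\begin{proposition}\label{prop:short}
Let $0<\theta<1$. There is $\sigma_0>0$ such that the following holds for $q$ and $n$ large in terms of $\theta$. Let $l\le\sigma_0n$, let $\Delta\neq0$ have degree at most $\sigma_0n$, and let $\alpha,\beta$ be bounded by $1$ on $\M_l,\M_{n-l}$. Suppose that $|\sum_a\alpha(a)\chi(a)|\le\omega q^l$ for all non-principal $\chi$ to moduli of degree at most $n$. Then
\[
\Disc(\alpha*\beta;\theta,\Delta)\le C^nq^n(\omega+q^{-l/2}).
\]
\end{proposition}
\begin{proof}
Put
\[
U(b)=\sum_{a,d}\alpha(a)\gamma(d)\indic_{d\mid ab-\Delta},\qquad V(b)=\sum_{a,d}\alpha(a)\gamma(d)\frac{\indic_{\gcd(ab,d)=1}}{\phi(d)}.
\]
By Cauchy--Schwarz it is enough to bound $\EE_{\M_{n-l}}|U-V|^2$ by $C^n(\omega^2q^{2l}+q^l)$.

Expand $U-V$ in non-principal characters. Characters modulo $d_1$ and $d_2$ are orthogonal for $\Eh$ unless they are induced by the same primitive character. Therefore
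\[
\Eh|U-V|^2\le\omega^2q^{2l}\sum_{d_1,d_2}\frac{\phi(\gcd(d_1,d_2))}{\phi(d_1)\phi(d_2)}\le C^n\omega^2q^{2l}.
\]

It remains to compare the two means. Define $V'$ by replacing $\indic_{\gcd(b,d)=1}$ in $V$ with the sum of $\mu(t)$ over $t\mid\gcd(b,d)$ of degree at most $l$. Then $|V(b)-V'(b)|$ is at most $C^n$ times the number of divisors of $b$ of degree at most $n$. So $V-V'$ has mean square at most $C^n$ for both means, and we may work with $V'$. For small $\sigma_0$, each term of $U\overline{V'}$ and of $|V'|^2$ has a period of degree at most $n-l$. Its two means are therefore equal.

In $|U|^2$, the terms with $a_1=a_2$ contribute at most $C^nq^l$ to either mean. For $a_1\ne a_2$, put $f=a_2(a_1b-\Delta)$. This runs over the elements of $\M_{n+l}$ in one class modulo $a_1a_2$. The two divisibility conditions become
\[
a_2d_1\mid f,\qquad a_1d_2\mid f+(a_2-a_1)\Delta.
\]
For small $\sigma_0$, Theorem~\ref{thm:main} applies with $\eta=(1-\theta)/2$. Let $\delta_1$ be its exponent. For each pair $a_1\ne a_2$, the two means differ by at most $C^nq^{2l-\delta_1n}$. The sum over all pairs is at most $C^n$ if $\sigma_0\le\delta_1/4$.
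\end{proof}

\subsection{Proofs of Theorems~\ref{thm:EH} and~\ref{thm:GEH}}
Theorem~\ref{thm:EH} is the case $l=n$ of Theorem~\ref{thm:GEH}. For the latter, put $\sigma=\min(\sigma_0,\eta)/2$. Consider a convolution $\alpha'*\beta'$ of total degree $n$, with both factors bounded by $C^n$. Its discrepancy has a power saving in each of the following cases.
\begin{enumerate}
\item[(a)] We have $\alpha'=1_j$ with $j\ge\sigma n$. This is Proposition~\ref{prop:smooth}.
\item[(b)] The function $\alpha'$ is a factorization function in a degree between $\sigma n$ and $2\sigma n$. This follows from Proposition~\ref{prop:short} and Lemma~\ref{lem:basic}(2).
\item[(c)] The function $\alpha'$ is supported on proper prime powers of a degree at least $\sigma n$. Here the divisor bound gives $\Disc\le C^n\sum_f|(\alpha'*\beta')(f)|\le C^nq^{n-\sigma n/2}$.
\end{enumerate}

By Lemma~\ref{lem:basic}(1) we may assume that $\alpha$ is basic. If all its factors $\pi_{u,v}$ have $uv\le\sigma n$, some group of them has total degree between $\sigma n$ and $2\sigma n$, and we are in case (b). If some factor has $uv>\sigma n$ and $v\ge2$, we are in case (c).

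Otherwise there is a factor $\pi_{u,1}$ with $u>\sigma n$. By (c), we may replace it with the restriction of $\Lambda/u$ to $\M_u$. Let $J=\lceil1/\sigma\rceil$, and let $\mu_0$ be the restriction of $\mu$ to degrees at most $\sigma n$. In degrees at most $n$, Heath-Brown's identity \cite{HB} reads
\[
\Lambda=\sum_{i=1}^J(-1)^{i-1}\binom Ji\,\mu_0^{*i}*1^{*(i-1)}*\deg.
\]
Fix the degree of each factor, which gives at most $C^n$ terms. A term with a factor of degree above $\sigma n$ is in case (a). In any other term, some group of factors puts us in case (b). In all cases $\alpha'$ and $\beta'$ are convolutions of at most $2J+2$ functions bounded by $n$, so they are bounded by $C^n$. \qed

\subsection{Proof of Corollary~\ref{cor:dk}}
The function $\gamma_{k,n}$ is supported in degrees at most $(1-1/k)n$ and is bounded by $k^{n+1}$. Apply Theorem~\ref{thm:EH} with $\theta=1-1/k$ and the class $-\Delta$. \qed

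\appendix
\section{Reciprocals of short polynomials}
\begin{lemma}\label{lem:critical}
Let $\lambda$ be a non-zero linear form on $\kk[T]/G$, where $G\neq0$, and let $0<w\le d$. Consider the polynomials $x$ of degree at most $d$, prime to $G$, such that $\lambda(y/x^2)=0$ whenever $\deg y<w$. They form a set of dimension less than $d+2-w/2$.
\end{lemma}
\begin{proof}
Replace $G$ by the least divisor through which $\lambda$ factors. Then $\deg G\ge1$, and the pairing $\lambda(yy')$ is perfect. Let $z$ be a root of $G$. Let $\mathcal C$ be an irreducible component of the closure of our set. It is a cone, so its intersection with the hyperplane $x(z)=0$ has dimension at least $\dim\mathcal C-1$.

Take a non-zero $\bar x$ in that intersection. Lift it to $x\in\kk[[t]][T]$ whose generic point lies in our set. By Hensel's lemma $x=x_1x_2$, where $x_1$ is monic and reduces to the part of $\bar x$ supported at the roots of $G$. The factor $x_2$ is a unit in $\kk[[t]][T]/G$.

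Suppose $2\deg x_1\le w$. Any integral polynomial $y$ can be written as $y_0+x_1^2y_1$, with $y_0,y_1$ integral and $\deg y_0<w$. Then $\lambda(y/x^2)=\lambda(y_1/x_2^2)$ is integral. Since the pairing is perfect, $1/x^2$ is integral modulo $G$. This contradicts $\bar x(z)=0$.

So $\bar x$ has more than $w/2$ roots among those of $G$, counted with multiplicity. Such polynomials lie in finitely many linear spaces of dimension less than $d+1-w/2$.
\end{proof}

For the next lemma, let $W=\{x_0+Gy:\deg y<d\}$ consist of non-zero polynomials of degree at most $d+D$, where $D\ge0$. Let $Z\subseteq\kk$ be a finite set containing no root of $G$, and let $\xi\in\kk^Z$ have exactly $s$ non-zero entries. Let $W^\circ$ be the complement in $W$ of the hyperplanes $x(z)=0$ for $z\in Z$, and put $\cL=\cL_\psi(\sum_z\xi_z/x(z))$.

\begin{lemma}\label{lem:kloos}
\leavevmode
\begin{enumerate}
\item We have $H^k_c(W^\circ,\cL)=0$ for $k>2d-\min(d,s)+D+1$.
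\item Let $\widetilde W$ be an affine space of polynomials, with an affine map onto a line whose fibers have the above form, with the same $G$, $d$ and $D$. Let $\cN$ be a complex on the line, in degrees $0$ and $1$, with no compactly supported cohomology. Then $H_c^k(\widetilde W^\circ,\cL\otimes\cN)=0$ for $k>2d-(d-s)_++D+3$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lagrange interpolation, any $d$ or fewer of the functions $x(z)$ are independent affine coordinates on $W$.

First suppose that every $\xi_z$ is non-zero. We show that $H_c^k(W^\circ,\cL)=0$ for $k>\max(2d-s,d+1)$. If $s\le d$, this follows from the K\"unneth formula, because $H_c^*(\Gm,\cL_\psi)$ lies in degree $1$.

If $s>d$, let $\overline{\cL}$ be the extension of $\cL$ by zero to the projective closure $\mathbb P^d$ of $W$. We must bound $H^*(\mathbb P^d,\overline{\cL})$. Stratify the hyperplane at infinity by the set of $z$ for which the homogeneous coordinate $x(z)$ vanishes. Then $H^*(\mathbb P^d,\overline{\cL})$ is built from $H^*(W,\overline{\cL})$ and the groups $H^*(S,\iota_S^!\overline{\cL})$, where $\iota_S$ is the inclusion of a stratum $S$. The first vanishes above degree $d$, by (C1).

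Suppose that exactly $c$ of the $x(z)$ vanish on $S$. Then $c\le d-1$, and $S$ has dimension $d-1-c$. It is affine, since $s>c$. Let $u=0$ be the hyperplane at infinity. Near $S$, up to a lisse twist, $\overline{\cL}$ is a smooth pullback of the sheaf
\[
\cL_\psi(\xi_1u/u_1+\dots+\xi_cu/u_c)
\]
on $\Gm^{c+1}$, extended by zero to $\Aff^{c+1}$. This sheaf is invariant under scaling. By (C3), its costalk at the origin is
\[
H_c^*(\Gm,\Ql)\otimes H_c^*(\Gm,\cL_\psi)^{\otimes c},
\]
which lies in degrees at most $c+2$. By (C1), the stratum contributes in degrees at most $(d-1-c)+(c+2)=d+1$, as required.

Now let $\xi$ be general. Resolve the extension by zero across the hyperplanes with $\xi_z=0$ by inclusion--exclusion. An intersection of $c$ of them appears in degree $c$. If $c\le d$, it is a space of the same form as $W$, with $d-c$ in place of $d$. It contributes in degrees at most
\[
c+\max(2(d-c)-s,\ d-c+1)\le\max(2d-s,\ d+1).
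\]
If $c>d$, the intersection has at most one point, and it is empty for $c>d+D$. This proves (1).

For (2) use the same resolution. If $c+s\le d$, the intersection maps onto the product of the line and $\Aff^s$, with affine spaces as fibers. Its contribution then vanishes by the K\"unneth formula. If $c>d-s$, it contributes in degrees at most $c+2(d-c)_++3$, and again $c\le d+D$. This gives the stated bound.
\end{proof}

\end{document}
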